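\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\En}{\mathcal E}
\newcommand{\Ma}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Det}{\operatorname{det}^{\star}}
\newcommand{\Detz}{\operatorname{det}_{\zeta}}

\begin{document}

\title[Determinants of discrete Laplacians]{Determinants of discrete Laplacians on curved manifolds, and the sharp remainder on flat surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a compact triangulated manifold of dimension $n$ with a piecewise smooth Riemannian metric, a flat unitary bundle, and Dirichlet, Neumann or mixed boundary conditions. Discretize each simplex by a periodic graph of mesh $1/N$ with smoothly varying weights. We prove that the log-determinant of the discrete Laplacian equals
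\[
A_nN^n+\dots+A_1N-2\zeta(0)\log N+A_0+\log\Detz\Delta+O(N^{-\kappa}),
\]
where the $A_j$ are local, $\Detz\Delta$ is the zeta-regularized determinant of the continuum Laplacian, and the range of $\kappa$ is explicit. The angles are arbitrary and the graphs need no symmetry. On the surfaces glued from squares or equilateral triangles that were studied by Izyurov and Khristoforov, we find the optimal order of the remainder. The proof matches a local expansion of the resolvent trace against the convergence of the low spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected manifold of dimension $n\ge2$, possibly with boundary, glued from finitely many simplices. We give it a Riemannian metric $g$ that is smooth on each closed simplex, and ask only that two simplices induce the same metric on a common face. Smooth Riemannian manifolds and polyhedral surfaces with arbitrary angles are examples. Each facet (face of dimension $n-1$) in $\partial X$ carries the Dirichlet or the Neumann condition. We also fix a flat unitary bundle of rank $d$ over the complement of the faces of codimension two; it may have monodromy around them. Let $\Delta$ be the Laplacian on its sections, $\zeta$ the spectral zeta function, and $\log\Detz\Delta=-\zeta'(0)$.

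A \emph{lattice} on $X$ is a sequence of weighted graphs of mesh $1/N$ that are periodic inside each simplex, are joined periodically along each face, and have weights depending smoothly on the position. Different simplices may carry different graphs. We require ellipticity and consistency with $g$; Section \ref{sec:setup} has the definitions. Let $L_N$ be the discrete Laplacian, so that $N^2L_N$ approximates $\Delta$, and let $\Det L_N$ be the product of its non-zero eigenvalues.

The remainder depends on the angles. At an inner point of a face of codimension two with total dihedral angle $\alpha$, the \emph{exponents} are the numbers
\[
\frac{|2\pi m+\vartheta|}{\alpha},\qquad\frac{\pi|m|}{\alpha},\qquad\frac{\pi|m+\frac12|}{\alpha}\qquad(m\in\Z).
\]
The first list applies to interior faces, with $e^{i\vartheta}$ an eigenvalue of the monodromy. The second applies to boundary faces where the boundary condition does not change, and the third to those where it does. Let $\nu>0$ be the infimum of all positive exponents.

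\begin{thm}\label{thm:main}
For every lattice on $X$ and every $\kappa<\min(1,2\nu)$,
\begin{equation}\label{eq:main}
\log\Det L_N=\sum_{j=0}^nA_jN^j-2\zeta(0)\log N+\log\Detz\Delta+\eps_N,\qquad\eps_N=O(N^{-\kappa}).
\end{equation}
The constants $A_j$ are local: $A_j=A_j(1)$, where $A_j(\chi)$ is a linear functional of a continuous, piecewise smooth function $\chi$ on $X$, and is determined by the lattice, the bundle and the boundary conditions in an arbitrarily small neighborhood of $\operatorname{supp}\chi$.
\end{thm}

Izyurov and Khristoforov \cite[Theorem 1.1]{IK} proved (\ref{eq:main}) with $\eps_N=o(1)$ for surfaces glued from unit squares or unit equilateral triangles, discretized by a periodic graph $\Gamma$ that has all the symmetries of the planar tiling. In this setting we obtain the optimal remainder.

\begin{thm}\label{thm:flat}
In the setting of \cite{IK}, with the punctures and the changes of boundary condition placed at vertices of the tiling,
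\[
\eps_N=O\big(N^{-2\min(1,\nu)}\big).
\]
\end{thm}

\begin{thm}\label{thm:sharp}
Let $X$ be a disc glued from unit squares, with the trivial line bundle. Suppose that four vertices cut $\partial X$ into arcs that are alternately Dirichlet and Neumann, and that $X$ is not a rectangle with these four corners. Let $\eps_N$ be the remainder for $\Gamma=\Z^2$, and $\eps_N^*$ the remainder for $\Gamma=(\Z+\frac12)^2$ with the two boundary conditions interchanged. Then there is $c>0$ such that, for large $N$,
\[
\eps_N^*-\eps_N\ge cN^{-2\min(1,\nu)}.
\]
\end{thm}

Thus the order in Theorem \ref{thm:flat} is attained on every such quadrilateral by at least one of the two problems, and no positive power of $N^{-1}$ bounds the remainder on all surfaces. It also follows that $2\nu$ cannot be replaced by a larger number in Theorem \ref{thm:main}. Neither can $1$: multiplying all conductances by $1+N^{-n-1}$ gives another lattice, and changes $\eps_N$ by a quantity of order $1/N$.

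Expansions like (\ref{eq:main}) were obtained for rectangles and tori by Duplantier and David \cite{DD}, for rectilinear polygons by Kenyon \cite{Ken}, and for square-tiled surfaces by Finski \cite{Fin}. The closest results to ours are \cite{IK}, where a remainder $O(N^{-\rho})$ with an unspecified $\rho>0$ is also indicated, and the work of Greenblatt \cite{Gr}. The latter treats polygons with integer vertices, the graph $\Z^2$ and Dirichlet conditions, with remainder $O(N^{-2/7}(\log N)^{23/14})$. All these surfaces are flat. For a diagonal metric on a rectangle, Sridhar \cite{Sr} found the asymptotics up to $O(1)$. In higher dimensions, the results we know of rely on an explicit spectrum, as for flat tori \cite{CJK,Ve}.

On a general manifold, Dodziuk \cite{Do} proved convergence of the eigenvalues of a combinatorial Laplacian, and limits of certain combinations of determinants are known \cite{Mu,RV}. Whether an individual determinant has an expansion from which $\Detz\Delta$ can be recovered is a problem stated in the introduction of \cite{Ve}. The authors of \cite{IK} doubted that schemes like Dodziuk's admit one.

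Theorem \ref{thm:main} answers this question for the Laplacian on sections of a flat bundle under regular subdivision, including Dodziuk's Laplacian on the edgewise subdivisions. It removes from \cite{IK} the assumptions of flatness, of special angles, of symmetry of the graph, and of dimension two. For the polygons of \cite{Gr}, where $\nu>\frac12$, it raises the exponent $\frac27$ to any $\kappa<1$. For an L-shaped domain with Dirichlet conditions, Theorem \ref{thm:flat} gives $O(N^{-4/3})$.

As in \cite{CJK,IK,Gr}, we write the log-determinant as an integral of a trace over all scales. As in \cite{Ve}, we use a power of the resolvent and expand it jointly in $N$ and the spectral parameter. We do not, however, study the limit on model cones. Instead we prove two estimates, each allowed to lose a fixed power of the scale: a local expansion to all orders, and the convergence of the spectrum. Their ranges of validity overlap, and comparing them there yields the asymptotics of every local coefficient.

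The tools behind these estimates are classical: the Combes--Thomas argument \cite{CT}, correctors from periodic homogenization \cite{BLP}, and Cl\'ement interpolation \cite{Cl} with the duality argument of finite element theory. The exponent $\min(1,2\nu)$ already occurs in the work of Bobenko and Skopenkov \cite{BS} on discrete period matrices. The use of Chebyshev polynomials for Theorem \ref{thm:flat} is modelled on the finite range decomposition of \cite{Ba}. The duality behind Theorem \ref{thm:sharp} is the one used in \cite{DD,Ken}.

We do not decide the endpoint $\kappa=\min(1,2\nu)$ in Theorem \ref{thm:main}, and we do not treat forms of higher degree or aperiodic graphs. Our singular points lie at vertices. In \cite{IK} they may lie elsewhere and be approximated at an unspecified speed, in which case no rate can be expected.

\section{Lattices, Laplacians and zeta functions}\label{sec:setup}

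A simplex may be glued to itself as long as the relative interior of every face is embedded; it is then counted with multiplicity in the star of a face. On an $n$-simplex $\sigma$ we use barycentric coordinates $y=(y_0,\dots,y_n)$, take $y_1,\dots,y_n$ as a chart, and put $\omega=\sqrt{\det g}$ and $\mathsf a=\omega g^{-1}$. We trivialize the bundle over each simplex, so that it is given by unitary matrices $U_{\sigma\sigma'}$ attached to common facets.

Let $\mathcal H$ consist of the families $u_\sigma\in H^1(\sigma,\C^d)$ with $u_\sigma=U_{\sigma\sigma'}u_{\sigma'}$ on common facets and $u_\sigma=0$ on Dirichlet facets. Then $\Delta$ is the operator in $L^2(\omega\,dy)$ of the form
\[
\En(u)=\int\mathsf a\nabla u\cdot\nabla\bar u\,dy,\qquad u\in\mathcal H.
\]
Denote its eigenvalues by $\lambda_1\le\lambda_2\le\dots$, and put $\mu_i=(1+\lambda_i)^{-1}$ and $k=\dim\ker\Delta$. Dirichlet--Neumann bracketing gives $\mu_i\asymp i^{-2/n}$. The continuation of $\zeta(s)=\sum_{i>k}\lambda_i^{-s}$ to $s=0$ will come out of the proof.

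We now define lattices. Fix an integer $R_0$. A \emph{point} of level $N$ is a pair $(\sigma,x)$ with $x\in\Z_{\ge0}^{n+1}$ and $\sum x_i=N$; it is located at $x/N\in\sigma$. Its \emph{type} consists of $\sigma$ and the vector $x\wedge R_0=(\min(x_i,R_0))_i$. Its \emph{face} is spanned by the vertices $i$ with $x_i\ge R_0$.

A lattice is given by a rule that prescribes, for each type, finite lists of labelled \emph{sites} and \emph{bonds}. One copy of each is placed at every point of that type, and $y_s$ denotes the location of a site $s$. A bond $e$ at $(\sigma,x)$ joins a site $s$ at this point to a site $s'$ at $(\sigma',x+v_e)$. The rule prescribes the labels of $s$ and $s'$, the vector $v_e$, and a chain of simplices from $\sigma$ to $\sigma'$ in which consecutive simplices share a facet containing the face of $(\sigma,x)$. Coordinates are matched across facets by the gluing.

For a $\C^d$-valued function $w$ on the sites, put $d_ew=\varphi_ew(s')-w(s)$, where $\varphi_e$ is the product of the matrices $U$ along the chain. If the face of $(\sigma,x)$ lies in a Dirichlet facet, $\varphi_e$ may instead be any prescribed matrix. Finally, the entries of the lists carry real weights $m_s,m_e,c_e$. These are smooth functions on $\sigma\times[0,1]$, evaluated at $(x/N,h)$, where $h=1/N$. We set
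\[
K_N(w)=\sum_ec_e|d_ew|^2,\qquad M_N(w)=\sum_sm_s|w(s)|^2+\sum_em_e|d_ew|^2,\qquad L_N=M_N^{-1}K_N,
\]
identifying forms with matrices. An ordinary graph Laplacian has $m_e=0$.

An \emph{$R$-link} is one of the following expressions:
\begin{itemize}
\item $w(s)-w(s')$, for two sites of one simplex within distance $Rh$;
\item $w(s)-U_{\sigma\sigma'}w(s')$, for sites $s$ in $\sigma$ and $s'$ in $\sigma'$ within $Rh$ of one point of the common facet;
\item $w(s)$, for a site within $Rh$ of a Dirichlet facet of its simplex.
\end{itemize}
For a suitable $R$, each $|d_ew|$ is at most a constant times a sum of boundedly many $R$-links nearby. The points with all $x_i\ge R_0$ form the \emph{bulk}. There we write $b$ for the labels of sites, and $e_-,e_+$ for the labels of the ends of $e$. We make two assumptions.

\smallskip
\noindent\textbf{(E)} For each $R$ there is $c>0$ such that, for large $N$, $K_N(w)$ is at least $c$ times the sum of the squared norms of all $R$-links, and $M_N(w)\ge c\sum_s|w(s)|^2$.

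\smallskip
\noindent\textbf{(C)} For all $y\in\sigma$ and $\xi\in\R^n$, with sums over the bulk lists of $\sigma$,
\[
\sum_bm_b(y,0)=\omega(y),\qquad\min_{q}\sum_ec_e(y,0)\big(\xi\cdot v_e+q(e_+)-q(e_-)\big)^2=\mathsf a(y)\xi\cdot\xi .
\]

We put $\Delta_N=N^2L_N$, $\En_N=h^{n-2}K_N$ and $\Ma_N=h^nM_N$. Define $\lambda_i^N$ and $\mu_i^N$ for $\Delta_N$ as for $\Delta$, with $\mu^N_i=0$ beyond the dimension. By (E), the kernel of $L_N$ consists of the restrictions of the flat sections in $\mathcal H$, so its dimension is $k$. Throughout, $N$ is large, and the constants $C,c>0$ do not depend on it.

Here are three examples.

(a) In \cite{IK}, each tile carries a copy of $N^{-1}\Gamma$, and the boundary conditions are imposed by even or odd reflection. Squares are cut along a diagonal to fit our definition. A discrete puncture lies at a fixed lattice offset from its vertex. The masses $m_s$ are constant, except that they are halved on the Neumann boundary; any fixed convention at the vertices of the tiling will do. Since $\Gamma$ is connected and periodic, the ends of a link are joined by a path of bounded length with the same parallel transport, on the double of $X$ if necessary. This gives (E). By symmetry, (C) holds after the weights are multiplied by a constant, which changes $\log\Det L_N$ by a polynomial in $N$.

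(b) The graphs of \cite{Gr} are lattices, once the polygon is cut into integer triangles of area $\frac12$.

(c) On any $X$, with a bundle that has no monodromy around the faces, subdivide each simplex edgewise into $N^n$ simplices. Let $\En_N$ and $\Ma_N$ be the restrictions of $\En$ and of the $L^2$ product to the piecewise linear sections. This is the Whitney form Laplacian of \cite{Do} in degree zero. On a polyhedral surface, the $c_e$ are the cotangent weights, which may be negative.

\section{The key formula}

Fix $p=n+2$ and a function $\chi$ as in Theorem \ref{thm:main}, acting on sites by multiplication by $\chi(y_s)$. Put
\[
\Theta_N(t)=\Tr\chi(1+t\Delta_N)^{-p},\qquad\Theta(t)=\Tr\chi(1+t\Delta)^{-p}.
\]
The next two lemmas are proved in Section \ref{sec:lemmas}.

\begin{lem}[Local expansion]\label{lem:local}
There are functions $\theta_j$ on $[0,\infty)$, locally H\"older of order $\frac12$, such that for all $J$ and all $\tau\ge0$, with $\rho=\max(1,\sqrt\tau)$,
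\begin{equation}\label{eq:local}
\Big|\Theta_N(\tau/N^2)-\sum_{j<J}\theta_j(\tau)N^{n-j}\Big|\le C_J\,\rho^2N^n(\rho/N)^J.
\end{equation}
Each $\theta_j(\tau)$ is a local linear functional of $\chi$.

If the weights are constant and $M_N$ is diagonal, then for every polynomial $P$, the trace $\Tr P(L_N)$ is a polynomial in $N$ of degree at most $n$ in the range $N\ge C(1+\deg P)$.
\end{lem}

\begin{lem}[Convergence of the spectrum]\label{lem:conv}
Let $\kappa<\min(1,2\nu)$. Then $\mu_i^N\le Ci^{-2/n}$ and $|\mu_i^N-\mu_i|\le CN^{-\kappa}$ for all $i$. Moreover,
\begin{equation}\label{eq:conv}
|\Theta_N(t)-\Theta(t)|\le CN^{-\kappa}t^{-p}
\end{equation}
for $0<t\le1$, and for all $t>0$ if $\chi=1$.
\end{lem}

We shall repeatedly use the invertibility of the Vandermonde matrix in the following form:
\begin{equation}\label{eq:V}
\Big|\sum_{j<J}z_jN^{-j}\Big|\le B\ \text{ for }N=N_1,2N_1,\dots,JN_1\quad\Longrightarrow\quad|z_j|\le C_JBN_1^j .
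\end{equation}

\begin{lem}[Matching]\label{lem:match}
There are numbers $a_j$ such that, for every $\kappa<\min(1,2\nu)$,
\[
\theta_j(\tau)=\tau^{(j-n)/2}\big(a_j+O(\tau^{-\kappa/2})\big)\quad(\tau\ge1),\qquad\Theta(t)\sim\sum_{j\ge0}a_jt^{(j-n)/2}\quad(t\to0).
\]
\end{lem}

\begin{proof}
Take $0<\kappa<\kappa_1<\min(1,2\nu)$ and put $\hat\theta_j(\rho)=\rho^{n-j}\theta_j(\rho^2)$. For $1\le\rho\le N$ and $\ell=\rho/N$, the two previous lemmas give
\begin{equation}\label{eq:overlap}
\Big|\ell^n\Theta(\ell^2)-\sum_{j<J}\hat\theta_j(\rho)\ell^j\Big|\le C_J\big(\rho^{n+2}\ell^J+\rho^{-\kappa_1}\ell^{-2p}\big).
\end{equation}
For $m=2,3$, the pairs $(\rho,N)$ and $(m\rho,mN)$ have the same $\ell$, so subtracting the two estimates eliminates $\Theta$. By (\ref{eq:V}) with $N_1\asymp\rho^{1+\eta}$,
\[
|\hat\theta_j(m\rho)-\hat\theta_j(\rho)|\le C\rho^{\eta j}\big(\rho^{n+2-\eta J}+\rho^{-\kappa_1+2p\eta}\big).
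\]
For fixed $j$, this is $O(\rho^{-\kappa})$ if we choose $\eta$ small and then $J$ large. Hence $a_j(\rho)=\lim_{i\to\infty}\hat\theta_j(2^i\rho)$ exists, is continuous, and differs from $\hat\theta_j(\rho)$ by $O(\rho^{-\kappa})$. It is invariant under multiplication of $\rho$ by $2$ and by $3$. Since $\log2/\log3$ is irrational, it is constant.

Given a small $\ell$, now take $N=\lceil\ell^{-Q}\rceil$ and $\rho=N\ell$ in (\ref{eq:overlap}), and replace $\hat\theta_j(\rho)$ by $a_j$. If $Q$ is large and then $J$ is large, the error is smaller than any prescribed power of $\ell$.
\end{proof}

Now let $\chi=1$, and put $\gamma=\int_0^\infty((1+\tau)^{-p}-\mathbf 1_{\tau<1})\frac{d\tau}\tau$. For $x>0$, a change of variable gives $\int_0^\infty((1+\tau x)^{-p}-\mathbf 1_{\tau<1})\frac{d\tau}\tau=\gamma-\log x$. Summing over the non-zero eigenvalues of $L_N$, we obtain the key formula
\begin{equation}\label{eq:key}
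\log\Det L_N=\gamma(\Theta_N(0)-k)-\int_0^{N^{-2}}\!\big(\Theta_N(t)-\Theta_N(0)\big)\frac{dt}t-\int_{N^{-2}}^\infty\!\big(\Theta_N(t)-k\big)\frac{dt}t .
\end{equation}
In the continuum, for $n/2<\operatorname{Re}s<p$,
\[
\int_0^\infty(\Theta(t)-k)t^{s-1}dt=\zeta(s)\int_0^\infty(1+t)^{-p}t^{s-1}dt.
\]
The last integral continues to $s^{-1}+\gamma+O(s)$ near $s=0$. Split the first one at $t_0\le1$ and use Lemma \ref{lem:match}. This shows that $\zeta$ is regular at $0$, that $\zeta(0)=a_n-k$, and that for $J>n$
\begin{equation}\label{eq:keycont}
\zeta'(0)+\gamma\zeta(0)=\int_{t_0}^\infty(\Theta-k)\frac{dt}t+\zeta(0)\log t_0+\sum_{j<J,\,j\ne n}\frac{2a_j}{j-n}t_0^{\frac{j-n}2}+O\big(t_0^{\frac{J-n}2}\big).
\end{equation}

\section{Proof of Theorem \ref{thm:main}}

Fix $0<\kappa<\min(1,2\nu)$ and a small $\eta>0$. Put $t_0=N^{-\eta}$, and choose $J$ so large that $N^{n+2}t_0^{J/2}\le N^{-1}$. We treat the terms of (\ref{eq:key}) in turn.

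For $\tau\le1$, the remainder $r_N(\tau)$ in (\ref{eq:local}) satisfies $|r_N(\tau)-r_N(0)|\le C\min(N^{-2},N^n\tau^{1/2})$. Hence, up to $O(1/N)$, the first two terms of (\ref{eq:key}) equal
\[
-\gamma k+\sum_{j\le n}N^{n-j}B_j,\qquad B_j=\gamma\theta_j(0)-\int_0^1\big(\theta_j(\tau)-\theta_j(0)\big)\frac{d\tau}\tau .
\]

On $[N^{-2},t_0]$ we use (\ref{eq:local}) again; its remainder contributes $O(1/N)$. By Lemma \ref{lem:match},
\[
N^{n-j}\theta_j(N^2t)=a_jt^{(j-n)/2}+O\big(N^{-\kappa}t^{(j-n-\kappa)/2}\big).
\]
For $j>n$, the error term contributes $O(N^{-\kappa})$, because $\kappa<1$. For $j\le n$, its integral can be extended to infinity at the cost of $O(N^{-\kappa}t_0^{-p})$, and then equals $N^{n-j}B_j'$, where
\[
B_j'=\int_1^\infty\big(\theta_j(\tau)-a_j\tau^{(j-n)/2}\big)\frac{d\tau}\tau .
\]

On $[t_0,\infty)$ we replace $\Theta_N$ by $\Theta$, at the same cost by (\ref{eq:conv}). Altogether, up to $O(N^{-\kappa}t_0^{-p})$, the last integral in (\ref{eq:key}) equals
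\[
\sum_{j\le n}N^{n-j}B_j'+\sum_{j<J,\,j\ne n}\frac{2a_j}{j-n}\big(t_0^{\frac{j-n}2}-N^{n-j}\big)+\zeta(0)\log(N^2t_0)+\int_{t_0}^\infty(\Theta-k)\frac{dt}t .
\]
By (\ref{eq:keycont}), the terms containing $t_0$ add up to $\zeta'(0)+\gamma(a_n-k)$, with an error $O(1/N)$. We arrive at (\ref{eq:main}) with $\eps_N=O(N^{-\kappa+p\eta})$ and
\begin{equation}\label{eq:A}
A_{n-j}=B_j-B_j'+\frac{2a_j}{j-n}\quad(j<n),\qquad A_0=B_n-B_n'-\gamma a_n .
\end{equation}
Since $\kappa$ and $\eta$ were arbitrary, this is the claimed bound. The formulae (\ref{eq:A}) make sense for every $\chi$ and involve only the local functionals $\theta_j(\tau)$ and their limits $a_j$. They define $A_j(\chi)$. \qed

\section{The remainder on triangulated and quadrangulated surfaces}

In this section we work in the setting of Theorem \ref{thm:flat} and put $\beta=\min(1,\nu)$. The following lemma is proved in Section \ref{sec:lemmas}.

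\begin{lem}[Second order convergence]\label{lem:second}
There are $C,Q$ such that $|\mu_i^N-\mu_i|\le Ci^QN^{-2\beta}$ for all $i$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\Lambda$ bound the spectra of all $L_N$. For $x=\Lambda\sin^2(\vartheta/2)$ with $0<\vartheta\le\pi$,
\[
\log x=\log(\Lambda/4)-2\sum_{m\ge1}\frac{\cos m\vartheta}m ,
\]
and $\cos m\vartheta$ is a polynomial in $x$ of degree $m$. Let $\psi$ be a smooth even function, equal to $1$ near $0$ and supported in $[-c,c]$ for a small $c$. For a large integer $R$, insert the factor $\psi(m/R)$ in the series, and call the resulting polynomial $P_R(x)$.

Let $\Psi$ be the Fourier transform of $(1-\psi(v))/|v|$. It is smooth away from $0$, and both $\Psi$ and $\Psi'$ decay faster than any power. Poisson summation gives, uniformly in $\vartheta$,
\[
\log x=P_R(x)-\sum_{j\in\Z}\Psi(R(\vartheta+2\pi j))=P_R(x)-\Psi(R\vartheta)+O(R^{-4}).
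\]

Let $N\in\{R,2R,4R,8R\}$, and let $\vartheta_i$ correspond to the eigenvalue $\lambda_i^N/N^2$ of $L_N$. By Lemma \ref{lem:conv}, $N\vartheta_i\ge c\sqrt i$ for $i>k$. By Lemma \ref{lem:second}, there are $\eta>0$ and $Q'$ such that
\[
N\vartheta_i=2\sqrt{\lambda_i/\Lambda}+O(i^{Q'}N^{-2\beta}),\qquad k<i\le N^\eta .
\]
The rapid decay of $\Psi$ and $\Psi'$ therefore yields
\[
\log\Det L_N=\Tr P_R(L_N)-kP_R(0)-\sum_{i>k}\Psi\Big(\frac{2R}N\sqrt{\lambda_i/\Lambda}\Big)+O(R^{-2\beta}).
\]
By Lemma \ref{lem:local}, the first two terms form a polynomial in $N$ of degree at most two, since $\deg P_R\le cR$. The sum depends only on $R/N$.

Let $\mathcal S$ be the operator $(\mathcal Sf)(N)=f(2N)$. Then $\mathcal Q=(1-\mathcal S)(1-\mathcal S/2)(1-\mathcal S/4)$ annihilates $1,N,N^2$ and maps $\log N$ to a constant. Applying it at $N=R$ and comparing with (\ref{eq:main}), we get $(\mathcal Q\eps)(R)=\mathrm{const}+O(R^{-2\beta})$. The constant vanishes because $\eps_N\to0$. On sequences that tend to zero, $1-2^{-j}\mathcal S$ is inverted by $\sum_{i\ge0}2^{-ij}\mathcal S^i$, and this series preserves the bound $O(R^{-2\beta})$. Thus $\eps_R=O(R^{-2\beta})$.
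\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For $\Gamma=\Z^2$, the conductances are $1$ inside $X$ and $\frac12$ along the boundary. Contract each Dirichlet arc to a vertex, obtaining a planar graph $G$. Let $\mathcal C_N$ be the effective conductance between these two vertices. By Kirchhoff's theorems, the weighted number of spanning trees of $G$ is $\mathcal C_N\det K_N$.

The dual graph has a vertex in each small square and one outer vertex. With the reciprocal conductances, its Laplacian grounded at the outer vertex is exactly the matrix $K_N^*$ of the second problem. Planar duality of spanning trees gives $\det K_N^*=\mathcal C_N\det K_N\big/\prod_{e\in G}c_e$. The logarithms of this product and of the products of the masses are affine in $N$. Hence $\log\det L_N^*-\log\det L_N-\log\mathcal C_N$ is affine in $N$.

Let $\Phi$ map $X$ conformally onto a rectangle, so that $u=\operatorname{Re}\Phi$ equals $0$ and $1$ on the two Dirichlet arcs, and put $\mathcal C=\En(u)$. Cut each small square along a diagonal. The discrete energy is then the Dirichlet integral of the piecewise linear interpolant. So $\mathcal C_N=\En(u_N)$, where $u_N$ minimizes $\En$ among piecewise linear functions with the same Dirichlet data as $u$. In particular, $\mathcal C_N\to\mathcal C$, and comparison with (\ref{eq:main}) shows that
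\[
\eps_N^*-\eps_N=\log(\mathcal C_N/\mathcal C).
\]

By orthogonality,
\[
\mathcal C_N-\mathcal C=\En(u_N-u)\ge\sum_{T}\min_{\xi\in\R^2}\int_T|\nabla u-\xi|^2,
\]
where $T$ runs over the small triangles. Since $\Phi$ is not a similarity, $\nabla^2u\ne0$ on some disc, and the triangles there contribute at least $cN^{-2}$. If $\nu<1$, take a vertex with exponent $\nu$ and a flat coordinate $z$ at it. As $\Phi$ is a conformal bijection, $\Phi'(z)\sim c_0z^{\nu-1}$ with $c_0\ne0$. By scaling, one triangle at that vertex contributes at least $cN^{-2\nu}$.
\end{proof}

\section{Proof of the Lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Write $M=M_N$ and $H=M+\tau K_N$, so that $(1+\tau L_N)^{-1}=H^{-1}M$. For a site $s$, let $B$ be the ball of radius $R$ around it in the graph distance, and let $H_B,M_B$ be the principal submatrices. Put
\[
\phi_R(s)=\operatorname{tr}_{\C^d}\,(H_B^{-1}M_B)^p(s,s),\qquad S_R(N)=N^{-n}\sum_s\chi(y_s)\phi_R(s).
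\]
For $R=\infty$ we take all sites, so $S_\infty(N)=N^{-n}\Theta_N(\tau/N^2)$.

\emph{Step 1: dependence on the weights.} By (E), $H(w)\ge c\sum|w(s)|^2+c\tau\sum|d_ew|^2$. The same bound holds for the real part, with $c/2$, if every weight is changed by a complex number of modulus at most some $\epsilon_0>0$. So $\phi_R(s)$ is a bounded holomorphic function of the weights on a ball of radius $\epsilon_0$ in the supremum norm. By Cauchy's estimates, its derivatives of each order, as multilinear forms in that norm, are bounded on the ball of radius $\epsilon_0/2$, uniformly in $R$, $\tau$ and $N$.

\emph{Step 2: decay.} Let $\psi=\epsilon\operatorname{dist}(s,\cdot)/\rho$. The Hermitian part of $e^\psi H_Be^{-\psi}$ has entries $H_B(s',s'')\cosh(\psi(s')-\psi(s''))$. The entries of $H$ are $O(\rho^2)$, so this matrix differs from $H_B$ by $O(\epsilon^2)$ in norm. For a small fixed $\epsilon$, we get $\|e^\psi H_B^{-1}M_Be^{-\psi}\|\le C$. If $v$ is supported in $B$, then
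\[
H^{-1}Mv-H_B^{-1}M_Bv=H^{-1}\big(Mv-HH_B^{-1}M_Bv\big).
\]
The bracket vanishes on $B$, so its norm is at most $C\rho^2e^{-\epsilon R/\rho}\|e^\psi v\|$. Telescoping the $p$-th powers gives
\begin{equation}\label{eq:decay}
|S_R(N)-S_\infty(N)|\le C\rho^2e^{-\epsilon R/\rho}.
\end{equation}

\emph{Step 3: expansion for fixed $R$.} Let $C_0$ be large and $N\ge2(n+1)C_0R$. Group the sites into classes according to their simplex, their label and $\xi=x\wedge C_0R$. Within a class, the balls $B$ with their incident bonds are isomorphic as labelled graphs, for all such $N$. Indeed, the coordinates of $\xi$ have a gap much wider than $R$. The ball lies in the star of the face spanned by the coordinates above the gap, and the rule does not see their values.

Suppose that $m+1$ coordinates of $\xi$ equal $C_0R$; there are $O(R^{n-m})$ such classes. The points of the class are $x=\xi+z$, where $z\ge0$ is an integer vector supported on these coordinates, with sum $N'=N-|\xi|$ and $|\xi|=\sum\xi_i$. Thus $y'=z/N'$ runs over a grid in an $m$-simplex $F$. A site or bond of $B$ is located at
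\[
y'+h(\xi+v-|\xi|y'),
\]
where $v=O(R)$ does not depend on $z$ or $N$. Consequently $\chi(y_s)\phi_R(s)=\Phi(y',h)$ for a function $\Phi$ defined on $F\times[0,c/R]$. The weights at $(y',h)$ are within $O(Rh)$ of those at $(y',0)$, which are limits of actual weights. So Step 1 and the chain rule give $|\partial_{y'}^\alpha\partial_h^j\Phi|\le C_{\alpha,j}R^j$.

Iterating the one-dimensional Euler--Maclaurin formula, we have for smooth $\phi$ on $F$
\[
(N')^{-m}\sum_z\phi(z/N')=\sum_{j<J}\Lambda_j(\phi)(N')^{-j}+O((N')^{-J}).
\]
Here the linear functionals $\Lambda_j$ and the error are bounded in terms of finitely many derivatives of $\phi$. Apply this to $\Phi(\cdot,h)$, substitute $N'=N(1-|\xi|h)$, expand in $h$, and sum over the classes. Uniformly in $\tau$, we obtain
\begin{equation}\label{eq:fixedR}
S_R(N)=\sum_{j<J}\theta_j^RN^{-j}+O\big((R/N)^J\big),\qquad\theta_j^R=O(R^j),\qquad N\ge CR.
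\end{equation}

If the weights are constant, $M$ is diagonal and $\deg P\le R$, then $P(L_N)(s,s)$ is constant on each class. The class has $\binom{N'+m}m$ elements. This proves the last assertion of the lemma.

\emph{Step 4: the limit $R\to\infty$.} Let $R\ge\rho$ be a power of two. Compare $S_R$ and $S_{2R}$ by (\ref{eq:decay}) and (\ref{eq:fixedR}), and apply (\ref{eq:V}) with $J=2j+1$ and $N_1\asymp Re^{\epsilon R/(J\rho)}$. This gives
\[
|\theta_j^{2R}-\theta_j^R|\le C\rho^2R^je^{-\epsilon R/(2\rho)}.
\]
Hence $\theta_j=\lim_R\theta_j^R$ exists, and $\theta_j-\theta_j^R$ satisfies the same bound. Taking $R\asymp\rho$, we get $|\theta_j|\le C\rho^{j+2}$.

If $N/\rho$ is bounded, this already implies (\ref{eq:local}). Otherwise, (\ref{eq:local}) follows from (\ref{eq:decay}) and (\ref{eq:fixedR}) with $R\asymp\sqrt{N\rho}$ and with $2J$ terms.

Since $L_N$ is bounded, $S_\infty(N)$ is Lipschitz in $\tau$, uniformly in $N$. Then (\ref{eq:V}) with $J=2j+1$ and $N_1\asymp|\tau-\tau'|^{-1/J}$ gives the H\"older bound. Finally, $S_R(N)$ involves only the sites within distance $CR/N$ of $\operatorname{supp}\chi$. So $\theta_j^R$ is local, and so is its limit.
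\end{proof}

For Lemma \ref{lem:conv} we need a regularity estimate in the continuum. Let $\dd$ be the distance to the union of all facets, and put $T=(1+\Delta)^{-1}$.

\begin{lem}\label{lem:reg}
Let $\kappa<\min(1,2\nu)$, $\|f\|=1$ and $u=Tf$. Then, for $0<r\le1$,
\[
\int_{\dd<r}|\nabla u|^2+r^2\int_{\dd>r}|\nabla^2u|^2\le Cr^\kappa .
\]
\end{lem}

\begin{proof}
The bound on the second term follows from that on the first by interior $H^2$ estimates in the layers $\dd\asymp2^ir$. Put $f_0=f-u$ and fix $\kappa<\kappa'<\min(1,2\nu)$.

Let $F$ be a face of dimension $j<n$. In its star we use barycentric coordinates $y'$ along $F$ and the remaining barycentric coordinates $z$, which range over a cone of dimension $n-j$. Let $Q_\varrho$ be the product of a cube of size $\varrho$ in $F$ and the part $|z|<\varrho$ of the cone, where $\varrho$ is small compared with the distance to $\partial F$. We claim that, for $r\le\varrho$,
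\begin{equation}\label{eq:tube}
\int_{Q_\varrho\cap\{|z|<r\}}|\nabla u|^2\le C(r/\varrho)^{\kappa'}\int_{Q_{2\varrho}}\big(|\nabla u|^2+\varrho^2|f_0|^2\big).
\end{equation}

Rescale to $\varrho=1$. Translations in $y'$ preserve the gluing and the boundary conditions. By difference quotients, $\nabla_{y'}u$ is in $H^1$ on each simplex of $Q_{3/2}$, with squared norm bounded by the integral on the right. So for almost every $y'$, the section $u(y',\cdot)$ satisfies on the cone
\[
\int\mathsf a^{zz}\nabla_zu\cdot\nabla_z\bar v=\int f_1\bar v-\int f_2\cdot\nabla_z\bar v
\]
for admissible $v$ supported in $|z|<1$. Here $f_1\in L^2$, and $f_2=\mathsf a^{zy'}\nabla_{y'}u$ is piecewise $H^1$. Put $\mathcal N=\|f_1\|^2+\|\nabla_{y'}u\|^2_{H^1}$, with norms in $z$. By the trace inequality, the integrals of $|f_2|^2$ and $|\nabla_{y'}u|^2$ over $|z|<r$ are at most $Cr\mathcal N$.

Freeze $\mathsf a^{zz}$ at $z=0$. The resulting form is the Dirichlet form of the metric cone normal to $F$, multiplied by the volume density of $F$, which is the same for all simplices. By separation of variables, a harmonic section on this cone is an orthogonal sum of homogeneous ones. A term of degree $\varsigma>0$ has energy proportional to $r^{n-j-2+2\varsigma}$ in the ball of radius $r$. This power is at least $\gamma_0=\min(1,2\nu)$: we have $\varsigma=1$ if $n-j=1$, and $\varsigma\ge\nu$ if $n-j=2$.

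Let $e(r)$ be the integral of $|\nabla_zu|^2$ over the ball of radius $r$. Comparing $u$ with its harmonic replacement in that ball, we get
\[
e(r')\le C\big((r'/r)^{\gamma_0}+r^2\big)e(r)+Cr\mathcal N,\qquad r'\le r\le c.
\]
Choose $\eta$ with $2C\eta^{\gamma_0}<\eta^{\kappa'}$, and iterate with $r'=\eta r$, starting from a small fixed radius. This gives $e(r)\le Cr^{\kappa'}(e(c)+\mathcal N)$. Integration in $y'$ proves (\ref{eq:tube}).

We now show by induction on $j$ that the $r$-neighborhood of the $j$-skeleton carries energy $O(r^\kappa)$. For $j=0$ this is (\ref{eq:tube}). For $j>0$, remove the $Cr$-neighborhood of the $(j-1)$-skeleton. Cover the rest, with bounded overlap, by sets $Q_\varrho$ at distance $\asymp\varrho$ from that skeleton, where $\varrho\ge r$ is dyadic. By (\ref{eq:tube}) and the induction hypothesis, their total contribution is at most $C\sum_\varrho(r/\varrho)^{\kappa'}(\varrho^\kappa+\varrho^2)\le Cr^\kappa$.
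\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conv}]
Equip the discrete sections with the Hilbert norm $\|w\|_N^2=\En_N(w)+\Ma_N(w)$. In this space, $T_N=(1+\Delta_N)^{-1}$ is the self-adjoint operator of the form $\Ma_N$.

For a large constant $R$, let $hDw(y)$ be the largest norm of an $R$-link within distance $Rh$ of $y$. Let $[F](y)$ be the root mean square of $|F|$ over the ball of radius $Rh$ around $y$. We enlarge $R$ a bounded number of times without comment. By (E), $\|Dw\|_{L^2}\le C\|w\|_N$.

\emph{Step 1: interpolation.} Let $\phi_x$ be the partition of unity obtained by normalizing the functions $\prod_i(1-|Ny_i-x_i|)_+$. Their sum is bounded below, as one sees by rounding $Ny$. On a facet, only the points $x$ of that facet contribute. Away from the facets, the $\phi_x$ are translates of one function of integral $h^n$.

Fix a bulk label $b_0$ in each simplex. For every location $x/N\in X$, choose a site within $O(h)$ in each simplex containing it; in the bulk, choose the site $(x,b_0)$. Project the values of $w$ at these sites orthogonally onto the subspace $V_x$ defined by the gluing and Dirichlet conditions on the facets through $x/N$. Call the result $W_x$. The defining relations of $V_x$ are links, so the projection changes the values by $O(hDw)$.

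Hence $\I w=\sum_xW_x\phi_x$ lies in $\mathcal H$, and
\begin{equation}\label{eq:interp}
|\nabla\I w|\le CDw,\qquad|\I w(y)-w(s)|\le ChDw(y)
\end{equation}
for sites $s$ of the same simplex within $O(h)$ of $y$. Use (C) in the bulk, and the trace inequality $\int_{\dd<Rh}|\I w|^2\le Ch\|\I w\|_{H^1}^2$ outside it. We get
\begin{equation}\label{eq:mass}
|\Ma_N(w,w')-\langle\I w,\I w'\rangle|\le Ch\|w\|_N\|w'\|_N .
\end{equation}
Let $\I^*$ be the adjoint of $\I$, viewed as a map into $L^2$. Then (\ref{eq:mass}) says that $\|T_N-\I^*\I\|\le Ch$.

Since $\|\I w\|_{H^1}\le C\|w\|_N$, min-max bounds the $i$-th eigenvalue of $\I^*\I$ by $C\mu_i$. Also $\Ma_N(w)\le C\|\I w\|^2+Ch^2\|w\|_N^2$, and the dimension is $O(h^{-n})$. Therefore $\mu_i^N\le Ci^{-2/n}$.

\emph{Step 2: approximation.} Testing (E) on $w(x,b)=\phi(x/N)q(b)$, with $\phi$ smooth, shows that the quadratic part in (C) is uniformly positive modulo constants. So the minimizer is $q(b)=q_b(y)\cdot\xi$, with $q_b$ smooth and $q_{b_0}=0$. The fluxes $j_e=c_e(y,0)(v_e+q_{e_+}-q_{e_-})$ satisfy
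\begin{equation}\label{eq:flux}
\sum_{e_+=b}j_e=\sum_{e_-=b}j_e,\qquad\sum_e(j_e\cdot\xi)v_e=\mathsf a\xi .
\end{equation}

Let $\|f\|=1$ and $u=Tf$, and let $u_h$ be the mollification of $u$ at scale $h$ inside each simplex. At the bulk sites $s=(x,b)$ where $u_h$ is defined, put
\[
\J u(s)=u_h(y_s)+hq_b(y_s)\cdot\nabla u_h(y_s).
\]
At the other sites, take the value of $u_h$ at a point of the same simplex within $O(h)$. The Poincar\'e and trace inequalities give
\begin{equation}\label{eq:J}
D\J u\le C[\nabla u],\qquad\|\J u\|_N\le C,\qquad\|\I\J u-u\|\le Ch .
\end{equation}
Put $G=[\nabla u]\mathbf 1_{\dd<9Rh}+h([\nabla u]+[\nabla^2u])\mathbf 1_{\dd>2Rh}$. Summing Lemma \ref{lem:reg} over dyadic layers and using $\kappa<1$, we obtain
\begin{equation}\label{eq:G}
\int G^2+\int G\,[\nabla u]\le Ch^\kappa .
\end{equation}

\emph{Step 3: the residual.} Write $\approx$ for equality up to $O(\int G\,Dw)$. We claim that $\En_N(\J u,w)\approx\En(u,\I w)$ for all $w$.

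Let $\Xi$ be $\nabla u_h$ multiplied by a cutoff with gradient $O(1/h)$ that vanishes for $\dd<4Rh$ and equals $1$ for $\dd>8Rh$. Put $\Xi_e=j_e\cdot\Xi$, so that $h|\nabla\Xi_e|\le CG$. By Taylor's formula and the Poincar\'e inequality,
\[
\En_N(\J u,w)\approx h^{n-1}\sum_{x,e}\Xi_e(hx)\,\overline{d_ew(x)},\qquad\En(u,\I w)\approx\int\mathsf a\Xi\cdot\nabla\overline{\I w}.
\]
In the bulk, write $w(x,b)=W_x+w'(x,b)$, where $w'=O(hDw)$. Then
\[
d_ew(x)=W_{x+v_e}-W_x+w'(x+v_e,e_+)-w'(x,e_-).
\]
In the sum containing $w'(x+v_e,e_+)$, shift $x$ and replace $\Xi_e(hx-hv_e)$ by $\Xi_e(hx)$; the error is admissible. The terms with $w'$ then cancel by the first identity in (\ref{eq:flux}). For the other terms we use $\I w(y+hv)-\I w(y)=\sum_x(W_{x+v}-W_x)\phi_x(y)$, and obtain
\[
\En_N(\J u,w)\approx\sum_e\int\Xi_e(y)\,\frac{\overline{\I w}(y+hv_e)-\overline{\I w}(y)}h\,dy\approx\sum_e\int\Xi_e\,v_e\cdot\nabla\overline{\I w}.
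\]
The second identity in (\ref{eq:flux}) proves the claim.

Consider $\mathcal R(w)=\langle\J u-\I^*f,w\rangle_N$. We have $\langle f,\I w\rangle=\En(u,\I w)+\langle u,\I w\rangle$. So the claim, (\ref{eq:mass}) and (\ref{eq:J}) give $|\mathcal R(w)|\le C\int G\,Dw+Ch\|w\|_N$. By (\ref{eq:J}) and (\ref{eq:G}), both $\|\mathcal R\|^2$ and $\mathcal R(\J u)$ are $O(h^\kappa)$. Therefore
\[
\|\I^*f\|_N^2=\|\mathcal R\|^2+\operatorname{Re}\langle f,\I\J u\rangle-\operatorname{Re}\mathcal R(\J u)=\langle Tf,f\rangle+O(h^\kappa).
\]
That is, $\|\I\I^*-T\|\le Ch^\kappa$. The non-zero spectra of $\I\I^*$ and $\I^*\I$ coincide, so $|\mu_i^N-\mu_i|\le Ch^\kappa$.

\emph{Step 4: traces.} We have $(1+t\Delta)^{-p}=F_t(T)$, where $F_t(\mu)=\mu^p(t+(1-t)\mu)^{-p}$. Let $t\le1$, and let $S,S'$ be non-negative operators with eigenvalues $O(i^{-2/n})$. The resolvent identity, telescoping, and H\"older's inequality in Schatten classes give
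\[
\|F_t(S)-F_t(S')\|_1\le Ct^{-p}\|S-S'\|,
\]
since $p-1>n/2$. Apply this to the pairs $(T_N,\I^*\I)$ and $(\I\I^*,T)$; multiplication by $\chi$ is bounded on both spaces. To pass from one pair to the other, put $\tilde F_t(\mu)=F_t(\mu)/\mu$. Then
\[
\Tr\chi F_t(\I^*\I)=\Tr\I\chi\I^*\tilde F_t(\I\I^*)=\Tr\chi F_t(\I\I^*)+O(ht^{-p}),
\]
because $\|\I\chi-\chi\I\|\le Ch$. This proves (\ref{eq:conv}) for $t\le1$.

Finally, let $\chi=1$ and $t\ge1$. The first $k$ eigenvalues of $T_N$ and of $T$ equal $1$. The others lie in an interval $[0,1-c]$, on which $|F_t'(\mu)|\le Ct^{-p}\mu^{p-1}$. Summing over $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:second}]
Let $E$ be the span of the first $l$ eigenfunctions of $\Delta$. We write $A\lesssim B$ if $|A|\le Cl^QB$ with fixed $C$ and $Q$. Let $r$ be the distance to the nearest vertex of the tiling. Let $\beta'$ be the minimum of $\frac32$ and of all exponents other than $0$ and $1$. Then $\beta'=\beta$ if $\nu<1$, and $\beta'>1$ otherwise.

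\emph{Step 1: eigenfunctions.} Near a vertex $o$, an eigenfunction is a Fourier--Bessel series. It is thus a sum of homogeneous terms whose degrees are exponents plus non-negative even integers. The term of degree $0$ is a flat section $u_o\in V_o$, and the term of degree $1$ is linear in each chart. For $r\le cl^{-1/2}$, the Bessel functions are uniformly comparable to powers of $r$, so the coefficients are controlled by the $L^2$ norm. Elsewhere we use interior estimates, after reflection in the boundary. For $u\in E$ with $\|u\|\le1$, this gives
\begin{equation}\label{eq:eigf}
u\lesssim1,\qquad u-u_o\lesssim r^\beta,\qquad\nabla u\lesssim r^{\beta-1},\qquad\nabla^mu\lesssim r^{\beta'-m}\quad(2\le m\le5),
\end{equation}
the second bound holding near $o$. Fix radial cutoffs $\psi_o$ with small supports, equal to $1$ near $o$. The sections $\psi_oz$, with $z\in V_o$ and $|z|\le1$, also satisfy (\ref{eq:eigf}).

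\emph{Step 2: approximate eigenfunctions.} On $\Gamma$, every periodic function of zero mean is the Laplacian of a unique periodic function of zero mean. We use this three times. First, displace the vertices periodically so that the coordinate functions become harmonic; let $\hat y_s$ be the new positions in $N^{-1}\Gamma$. By Taylor's formula, $\Delta_N$ maps the function $s\mapsto u(\hat y_s)$ to $-Q_s:\nabla^2u+O(h)$, where $Q_s$ is a periodic tensor. Its mean is the identity, by (C). So adding a term $h^2q^{(2)}_s:\nabla^2u$ turns the leading term into $\Delta u$. The coefficient of $h\nabla^3u$ then has zero mean, because that mean is a $3$-tensor invariant under rotation by $\pi$. A term $h^3q^{(3)}_s:\nabla^3u$ removes it.

By uniqueness, these corrections commute with the symmetries of $\Gamma$. So in this proof we may define
\[
\J u(s)=\big(u+h^2q_s^{(2)}:\nabla^2u+h^3q_s^{(3)}:\nabla^3u\big)(\hat y_s)\qquad\text{for }r\ge Rh,
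\]
independently of the chart and compatibly with reflections. At the other sites, put $\J u(s)=u(y_s)$. The links of $\J u$ near a vertex are $\lesssim h^\beta$. Hence $Zu=\Delta_N\J u-\J\Delta u$ satisfies
\begin{equation}\label{eq:Z}
Zu\lesssim h^2r^{\beta'-4}\quad(r\ge2Rh),\qquad Zu\lesssim h^{\beta-2}\quad(r<2Rh).
\end{equation}
Moreover, $Z(\psi_oz)=O(h^2)$ everywhere, since $\psi_oz$ is flat near $o$.

If $u$ and $v$ satisfy (\ref{eq:eigf}) and extend by reflection, then
\begin{equation}\label{eq:gram}
\Ma_N(\J u,\J v)-\langle u,v\rangle\lesssim h^2 .
\end{equation}
Indeed, the corrector terms and the sites with $r=O(h)$ contribute $\lesssim h^2$. The function $u\cdot\bar v$ is even under reflections, and its derivatives of order $m\le3$ are $\lesssim r^{-m}$. Decompose it by a partition of unity, on the double of $X$, into pieces of dyadic size $\asymp r$. By Poisson summation, the quadrature error for one piece is $\lesssim r^2(h/r)^3$. These errors sum to $\lesssim h^2$.

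Now let $u\in E$ with $\|u\|\le1$. The symmetry of $\Delta_N$ and of $\Delta$, together with (\ref{eq:gram}), gives for $v=\psi_oz$
\begin{equation}\label{eq:flat}
\Ma_N(Zu,\J v)=\Ma_N(\J u,\J\Delta v+Zv)-\Ma_N(\J\Delta u,\J v)\lesssim h^2 .
\end{equation}
For $v\in E$ with $\|v\|\le1$, we have $\J(v-\sum_o\psi_ov_o)\lesssim(r+h)^\beta$. By (\ref{eq:Z}) and (\ref{eq:flat}),
\[
\Ma_N(Zu,\J v)\lesssim h^{2\beta}+h^2\int_h^1r^{\beta'+\beta-3}dr\lesssim h^{2\beta}.
\]
Combined with (\ref{eq:gram}), this yields
\begin{equation}\label{eq:energy}
\En_N(\J u,\J v)-\En(u,v)\lesssim h^{2\beta}.
\end{equation}

Next, let $w$ be any discrete section with $\|w\|_N=1$, and let $W_o\in V_o$ be as in the definition of $\I w$. Apply the Sobolev--Poincar\'e inequality from $H^1$ to $L^8$ to $\I w$ on sectors of radius $r+h$, and use (\ref{eq:interp}). This gives $|w|,|W_o|\le Ch^{-1/4}$, and $|w-W_o|\le C(1+r/h)^{1/4}$ near $o$. So $w-\sum_o\J(\psi_oW_o)=O((1+r/h)^{1/4})$ everywhere. By (\ref{eq:Z}) and (\ref{eq:flat}),
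\begin{equation}\label{eq:res}
\Ma_N(Zu,w)\lesssim h^{7/4}+h^\beta+h^{7/4}\int_h^1r^{\beta'-11/4}dr\lesssim h^\beta .
\end{equation}

\emph{Step 3: eigenvalues.} It suffices to treat $i\le h^{-\eta}$ for a small fixed $\eta$, since otherwise the claim is trivial for large $Q$. As $\mu_i\asymp1/i$, there is $l\in[i,Ci]$ with $\mu_l-\mu_{l+1}\ge cl^{-2}$. Decompose $T_N$ with respect to $\J E$ and its orthogonal complement. Let $S_1,S_2$ be the diagonal blocks and $Y$ the off-diagonal one.

By (\ref{eq:gram}) and (\ref{eq:energy}), the eigenvalues of $S_1$ differ from $\mu_1,\dots,\mu_l$ by $\lesssim h^{2\beta}$. For $v\in E$ we have $T_N\J v=\J Tv-T_NZTv$, so (\ref{eq:res}) gives $\|Y\|\lesssim h^\beta$.

If $\eta$ is small, Lemma \ref{lem:conv} shows that the ordered eigenvalues of $S_1\oplus S_2$ are within $o(l^{-2})$ of those of $T$. Hence the $l$ largest belong to $S_1$, and they are separated from the spectrum of $S_2$ by a gap $\gamma_1\ge cl^{-2}/2$. By the Cauchy--Schwarz inequality,
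\[
T_N\le\big(S_1+\|Y\|^2/\gamma_1\big)\oplus\big(S_2+\gamma_1\big).
\]
By min-max, $\mu_i^N$ is therefore at least the $i$-th eigenvalue of $S_1$ and exceeds it by at most $\|Y\|^2/\gamma_1\lesssim h^{2\beta}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} R. Bauerschmidt, \emph{A simple method for finite range decomposition of quadratic forms and Gaussian fields}, Probab. Theory Related Fields 157 (2013).

\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou, \emph{Asymptotic analysis for periodic structures}, North-Holland, 1978.

\bibitem{BS} A. Bobenko and M. Skopenkov, \emph{Discrete Riemann surfaces: linear discretization and its convergence}, arXiv:1210.0561.

\bibitem{CJK} G. Chinta, J. Jorgenson and A. Karlsson, \emph{Zeta functions, heat kernels, and spectral asymptotics on degenerating families of discrete tori}, Nagoya Math. J. 198 (2010), 121--172.

\bibitem{Cl} Ph. Cl\'ement, \emph{Approximation by finite element functions using local regularization}, RAIRO Anal. Num\'er. 9 (1975).

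\bibitem{CT} J. M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem{Do} J. Dodziuk, \emph{Finite-difference approach to the Hodge theory of harmonic forms}, Amer. J. Math. 98 (1976), 79--104.

\bibitem{DD} B. Duplantier and F. David, \emph{Exact partition functions and correlation functions of multiple Hamiltonian walks on the Manhattan lattice}, J. Stat. Phys. 51 (1988), 327--434.

\bibitem{Fin} S. Finski, \emph{Spanning trees, cycle-rooted spanning forests on discretizations of flat surfaces and analytic torsion}, arXiv:2001.05162.

\bibitem{Gr} R. L. Greenblatt, \emph{Discrete and zeta-regularized determinants of the Laplacian on polygonal domains with Dirichlet boundary conditions}, arXiv:2102.04837.

\bibitem{IK} K. Izyurov and M. Khristoforov, \emph{Asymptotics of the determinant of discrete Laplacians on triangulated and quadrangulated surfaces}, Comm. Math. Phys. 394 (2022), 531--572.

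\bibitem{Ken} R. Kenyon, \emph{The asymptotic determinant of the discrete Laplacian}, Acta Math. 185 (2000), 239--286.

\bibitem{Mu} W. M\"uller, \emph{Analytic torsion and R-torsion of Riemannian manifolds}, Adv. Math. 28 (1978), 233--305.

\bibitem{RV} N. Reshetikhin and B. Vertman, \emph{Combinatorial quantum field theory and gluing formula for determinants}, arXiv:1403.6170.

\bibitem{Sr} A. Sridhar, \emph{Asymptotic determinant of discrete Laplace--Beltrami operators}, arXiv:1501.02057.

\bibitem{Ve} B. Vertman, \emph{Regularized limit of determinants for discrete tori}, arXiv:1502.04541.

\end{thebibliography}

\end{document}
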